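\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Hdim}{H.dim}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[Quasicircles of arbitrary distortion]{Asymptotic variance and\\ quasicircles of arbitrary distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

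\begin{abstract}
Astala, Ivrii, Per\"al\"a and Prause proved that the maximal asymptotic variance of the Beurling transform satisfies $0.87913\le\Sigma^2\le1$. Their lower bound comes from $k$-quasicircles of dimension about $1+0.87913\,k^2$ with $k$ small. We remove the smallness assumption by bounding the maximal dimension $D(k)$ of a $k$-quasicircle from below, explicitly in terms of $\Sigma^2$, for every $k$. With a recent estimate of Hedenmalm for $\Sigma^2$, this gives $D(k)>1+0.85\,k^2$ for all $0<k<1$. The same method shows that the bounded universal integral means spectrum is at least $\Sigma^4\tau^2/4$ for all $0\le\tau\le2$. Finally, we prove that $D(k)=1+\Sigma^2k^2+\Xi k^4+o(k^4)$ for a real constant $\Xi\ge\Sigma^4-1$.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-quasicircle} is the image of a circle under a quasiconformal map of the sphere whose Beltrami coefficient is bounded by $k<1$. Let $D(k)$ be the supremum of the Hausdorff dimensions of such curves. Smirnov \cite{Smi} proved that
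\begin{equation}\label{eq:smirnov}
D(k)\le 1+k^2,\qquad 0<k<1.
\end{equation}
To test the sharpness of this bound, Astala, Ivrii, Per\"al\"a and Prause \cite{AIPP}, building on work of McMullen \cite{McM}, introduced the constant
\[
\Sigma^2=\sup_{|\mu|\le\chi_\DD}\sigma^2(\mathcal S\mu),\qquad
\sigma^2(g)=\limsup_{R\to1^+}\frac{1}{2\pi|\log(R-1)|}\int_0^{2\pi}|g(Re^{i\theta})|^2\,d\theta,
\]
where $\mathcal S\mu(z)=-\frac1\pi\int\mu(\zeta)(z-\zeta)^{-2}\,dm(\zeta)$ is the Beurling transform. Their main theorem is
\begin{equation}\label{eq:aipp}
0.87913\le\Sigma^2\le1 .
\end{equation}
The lower bound is realised by nearly circular Julia sets. Its geometric meaning is expressed by the inequalities
\begin{equation}\label{eq:infinitesimal}
\liminf_{k\to0}\frac{D(k)-1}{k^2}\ge\Sigma^2,\qquad
\liminf_{\tau\to0}\frac{B(\tau)}{\tau^2/4}\ge\Sigma^2,
\end{equation}
also from \cite{AIPP}. Here $B(\tau)$ is the universal integral means spectrum, which we take to be the supremum of
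\[
\beta_f(\tau)=\limsup_{r\to1^-}\frac{1}{|\log(1-r)|}\log\int_0^{2\pi}|f'(re^{i\theta})|^\tau\,d\theta
\]
over \emph{bounded} conformal maps $f$ of the unit disk.

Both ends of \eqref{eq:aipp} have since been improved. Hedenmalm \cite{Hed1}, using a theorem of Wennman \cite{Wen}, identified $1-\Sigma^2$ with the discrepancy density of hyperbolic zero packing and proved that $\Sigma^2<1$. His numerical evaluation of the $\{12,3\}$ lattice of zeros in the recent preprint \cite{Hed2} gives
\begin{equation}\label{eq:lattice}
\Sigma^2>0.9476 .
\end{equation}
Ivrii \cite{Ivr1} showed that the first inequality in \eqref{eq:infinitesimal} is an equality:
\begin{equation}\label{eq:ivrii}
D(k)=1+\Sigma^2k^2+\OO(k^{8/3-\varepsilon}).
\end{equation}

These lower bounds for $D(k)$ are infinitesimal, and they say nothing about a given distortion such as $k=1/2$. Our main result is that a lower bound for $\Sigma^2$ propagates, with little loss, to the whole range of distortions.

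\begin{theorem}\label{thm:main}
Let $0<k<1$ and $\gamma=\bigl(\frac4\pi\arctan k\bigr)^2$. Then
\begin{equation}\label{eq:main1}
D(k)\ \ge\ \frac{1-k^4}{1-\Sigma^2k^2}\ =\ 1+k^2\,\frac{\Sigma^2-k^2}{1-\Sigma^2k^2}
\end{equation}
and
\begin{equation}\label{eq:main2}
1-\frac1{D(k)}\ \ge\ \Sigma^2\,\frac{\gamma(5+\gamma)}{9}-\frac{\gamma^2}{6}.
\end{equation}
\end{theorem}

The first estimate has the correct quadratic term at the origin, and the second takes over when $k$ is large. Inserting \eqref{eq:lattice}, we find that Smirnov's bound never overestimates $D(k)$ by more than $0.15\,k^2$.

\begin{corollary}\label{cor:numbers}
For every $0<k<1$,
\[
1+0.85\,k^2<D(k)\le1+k^2 .
\]
For $0<k\le0.64$, one has $D(k)>1+0.87913\,k^2$.
\end{corollary}

For comparison, the snowflakes of Astala, Rohde and Schramm quoted in \cite{AIPP} have dimension about $1+0.69\,k^2$. Some further values are listed in Table \ref{table}.

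\begin{table}[htbp]
\renewcommand{\arraystretch}{1.2}
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$k$ & $0.1$ & $0.3$ & $0.5$ & $0.7$ & $0.9$\\ \hline
Using \eqref{eq:aipp} & $0.876$ & $0.856$ & $0.806$ & $0.755$ & $0.734$\\ \hline
Using \eqref{eq:lattice} & $0.946$ & $0.937$ & $0.914$ & $0.857$ & $0.864$\\ \hline
\end{tabular}
\end{center}
\medskip
\caption{Lower bounds for $(D(k)-1)/k^2$ from Theorem \ref{thm:main}}
\label{table}
\end{table}

The second inequality in \eqref{eq:infinitesimal} also has a global form.

\begin{theorem}\label{thm:beta}
For every $0\le\tau\le2$, we have $B(\tau)\ge\Sigma^4\,\tau^2/4$.
\end{theorem}

Binder, Ivrii, Prause and Smirnov \cite{BIPS} have recently proved that $B(\tau)\le\tau^2/4$ for $|\tau|\le 2$. Since $\Sigma^4>0.897$ by \eqref{eq:lattice}, the spectrum is now known to within eleven per cent on all of $[0,2]$. Earlier, Kayumov \cite{Kay} obtained the lower bound $\tau^2/5$ for $0<\tau\le2/5$. At the point $\tau=1$, the computer-assisted bound $B(1)>0.23$ of Beliaev and Smirnov \cite{BS} is slightly better than ours.

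Our last result shows that \eqref{eq:main1} is accurate up to order $k^4$, and that $D(k)$ has a well-defined term of this order.

\begin{theorem}\label{thm:fourth}
There is a real constant $\Xi\ge\Sigma^4-1$ such that
\[
D(k)=1+\Sigma^2k^2+\Xi\,k^4+o(k^4),\qquad k\to0 .
\]
\end{theorem}

Hedenmalm \cite{Hed1} suggested that the error in \eqref{eq:ivrii} might be $\OO(k^3)$, and Ivrii \cite{Ivr1} asked whether $D(k)$ has a cubic coefficient. Theorem \ref{thm:fourth} answers both questions and supplies the next coefficient, through the variational formula \eqref{eq:Xi}. The $k$-quasicircles are, up to M\"obius maps, the images of the unit circle under conformal maps with a $t$-quasiconformal extension, where $t=2k/(1+k^2)$, see \cite{Kuh,Smi}. In this parameter, the maximal dimension is
\[
1+\frac{\Sigma^2}{4}\,t^2+\frac{2\Sigma^2+\Xi}{16}\,t^4+o(t^4),
\]
and the coefficient of $t^4$ is strictly positive.

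We do not narrow the numerical range of $\Sigma^2$, and the three theorems are independent of \eqref{eq:lattice}. We have not been able to determine the sign of $\Xi$, or to keep the constant $0.87913$ for all $k$.

The proofs of the lower bounds are a quantitative version of an observation of Prause and Smirnov \cite{PS}. They noted that, by rigidity in the Schwarz lemma, equality in \eqref{eq:smirnov} for one $k$ would give equality for all $k$, and they derived consequences for integral means. We encode a Beltrami coefficient by a Lyapunov exponent, which is a holomorphic function with real part at least $1/2$, as in Astala's work \cite{Ast}. Its first Taylor coefficient turns out to be the asymptotic variance. For Theorem \ref{thm:fourth}, we extend the periodisation argument of \cite{AIPP} to stopping times. This produces a bounded Bellman function, which plays the role of a sub-action in ergodic optimisation \cite{Jen}.

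\section{Holomorphic families}\label{sec:families}

We use the standard theory of the Beltrami equation, for which see \cite{Ahl,AIM}.

\subsection{Two parameters}
Let $\HH=\{z=x+iy: y>0\}$, and let $\M$ be the set of measurable functions with $|\mu|\le\chi_\HH$. Put $\mu^*(z)=\overline{\mu(\bar z)}$. For $s,t\in\DD$, let $f_{s,t}=f^\mu_{s,t}$ be the quasiconformal map of $\C$ that fixes $0$ and $1$ and has Beltrami coefficient $s\mu+t\mu^*$. It depends holomorphically on $(s,t)$, and by uniqueness,
\begin{equation}\label{eq:symmetry}
\overline{f_{s,t}(\bar z)}=f_{\bar t,\bar s}(z).
\end{equation}
In particular, $f_{s,\bar s}$ preserves $\R$ and $\HH$. By the antisymmetric representation of quasicircles \cite{Kuh,Smi}, every $k$-quasicircle is a M\"obius image of $f^\mu_{k,-k}(\R\cup\{\infty\})$ for some $\mu\in\M$. As $\M$ is invariant under real translations,
\begin{equation}\label{eq:antisym}
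D(k)=\sup_{\mu\in\M}\Hdim f^\mu_{k,-k}([0,1]).
\end{equation}

\begin{lemma}\label{lem:strip}
Suppose that $\eta\in\DD$ satisfies
\begin{equation}\label{eq:strip}
\Bigl|\frac{\eta-r}{1-r\eta}\Bigr|\le k\qquad\text{for some }r\in(-1,1).
\end{equation}
Then $f^\mu_{\alpha\eta,\bar\alpha\eta}(\R\cup\{\infty\})$ is a $k$-quasicircle whenever $\mu\in\M$ and $|\alpha|=1$.
\end{lemma}

\begin{proof}
The curve is the image of $\R\cup\{\infty\}$ under $f_{\alpha\eta,\bar\alpha\eta}\circ f_{\alpha r,\bar\alpha r}^{-1}$. At almost every point, the modulus of the Beltrami coefficient of this map is the pseudohyperbolic distance between $c\eta$ and $cr$ for some $|c|\le1$. By the Schwarz--Pick lemma, it is at most $k$.
\end{proof}

\subsection{Dyadic intervals}
For a dyadic interval $I=[x_0,x_1]$, write
\[
A_I(z)=x_0+|I|z,\qquad \mu_I=\mu\circ A_I,\qquad f[I]=f(x_1)-f(x_0).
\]
Let $Q=[0,1]\times(0,1]$ and $W=[0,1]\times(\frac12,1]$, and put $Q_I=A_I(Q)$, $W_I=A_I(W)$. If $f$ is a quasiconformal map of $\C$, then by quasisymmetry the diameter of $f(Q_I)$, the square root of the area of $f(W_I)$, and the distance from any point of $f(W_I)$ to $f(\R)$ are all comparable to $|f[I]|$.

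The left and right halves of $I$ are denoted by $I_+$ and $I_-$. When $I=[0,1]$, we abbreviate $\mu_{I_\pm}$ to $\mu_\pm$. For a function $U$ on $\M$, we set $\PP U(\mu)=\frac12(U(\mu_+)+U(\mu_-))$. Define
\[
w(\mu;s,t)=2f^\mu_{s,t}(1/2)-1,\qquad \ell_\pm=\log(1\pm w),
\]
with the branches that vanish at $s=t=0$. By compactness of normalised quasiconformal maps, $\re\ell_\pm$ is bounded on compact subsets of $\DD^2$, uniformly in $\mu$. The same then holds for the holomorphic functions $\ell_\pm$ and their derivatives.

Let $\E$ denote integration over $x\in[0,1]$. Let $I_j=I_j(x)$ be the dyadic interval of generation $j$ (that is, of length $2^{-j}$) containing $x$. Put $\mu_j=\mu_{I_j}$, and define signs $\epsilon_j$ by $I_{j+1}=(I_j)_{\epsilon_j}$. The normalised solution for $\mu_I$ is $(f\circ A_I-f(x_0))/f[I]$. Therefore
\begin{equation}\label{eq:cocycle}
f_{s,t}[I_n]=2^{-n}e^{L_n(s,t)},\qquad L_n(s,t)=\sum_{j<n}\ell_{\epsilon_j}(\mu_j;s,t).
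\end{equation}
Since the increments $f_{s,t}[I]$ of generation $n$ add up to $1$,
\begin{equation}\label{eq:meanone}
\E\, e^{L_n(s,t)}=1 .
\end{equation}

\subsection{Localisation}

\begin{lemma}\label{lem:local}
For each $\rho<1$, there are $C,c>0$ with the following property. If $\mu,\nu\in\M$ agree outside a set of spherical area $\varepsilon$, then
\[
|\ell_\pm(\mu;s,t)-\ell_\pm(\nu;s,t)|\le C\varepsilon^c,\qquad |s|,|t|\le\rho .
\]
Moreover, $|\re\ell_\pm(\mu;k,-k)-\re\ell_\pm(\nu;k,-k)|\le Ck^2\varepsilon^c$ for $0\le k\le\rho$.
\end{lemma}

\begin{proof}
For $0\le u\le1$, let $f_u$ be the map $f_{s,t}$ associated with $(1-u)\mu+u\nu$. The derivative in $u$ of its Beltrami coefficient is $\omega=s(\nu-\mu)+t(\nu-\mu)^*$, which vanishes off a set $Z$ of spherical area at most $2\varepsilon$. The variational formula \cite[Chapter V]{Ahl} reads
\begin{equation}\label{eq:variation}
\partial_uf_u(z)=-\frac1\pi\int_\C\omega(\zeta)\,(\partial f_u(\zeta))^2\,R(f_u(\zeta),f_u(z))\,dm(\zeta),
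\end{equation}
where $R(\zeta,z)=z(z-1)/\bigl(\zeta(\zeta-1)(\zeta-z)\bigr)$. A change of variables gives
\[
|\partial_uf_u(1/2)|\le C\int_{f_u(Z)}|R(\zeta,f_u(1/2))|\,dm(\zeta).
\]
The point $f_u(1/2)$ stays in a compact subset of $\C\setminus\{0,1\}$. Hence $(1+|\zeta|^2)^2R(\zeta,f_u(1/2))$ is bounded in $L^{3/2}$ of the spherical measure. By area distortion \cite{Ast}, applied on $\DD$ to $f_u(z)$ and to $1/f_u(1/z)$, the spherical area of $f_u(Z)$ is at most a constant times a positive power of $\varepsilon$. H\"older's inequality and integration in $u$ now prove the first estimate.

By \eqref{eq:symmetry}, for real $k$,
\begin{equation}\label{eq:even}
\re\ell_\pm(\mu;k,-k)=\tfrac12\bigl(\ell_\pm(\mu;k,-k)+\ell_\pm(\mu;-k,k)\bigr).
\end{equation}
The right hand side is an even holomorphic function of $k\in\DD$ vanishing at the origin. The second estimate thus follows from the first and the Schwarz lemma.
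\end{proof}

\section{Bloch functions and martingales}\label{sec:bloch}

The vector field $v=v_\mu=\partial_sf_{s,0}|_{s=0}$ equals $-\frac1\pi\int\mu(\zeta)R(\zeta,z)\,dm(\zeta)$. It is continuous, vanishes at $0$ and $1$, is $\OO(|z|\log|z|)$ at infinity, and satisfies $\bar\partial v=\mu$. In the lower half-plane it is holomorphic, and for $z\in\HH$,
\begin{equation}\label{eq:bloch}
v''(\bar z)=-\frac2\pi\int_\HH\frac{\mu(\zeta)}{(\zeta-\bar z)^3}\,dm(\zeta),\qquad y\,|v''(\bar z)|\le\frac4\pi .
\end{equation}
Set $g(\mu)=2v_\mu(1/2)$. Differentiating \eqref{eq:cocycle}, we obtain Makarov's dyadic martingale \cite{Mak} of the Bloch function $v'$:
\[
G_n:=\partial_sL_n(0,0)=\frac{v[I_n]}{|I_n|}=\sum_{j<n}\epsilon_j\,g(\mu_j).
\]
By \eqref{eq:symmetry}, $\partial_tL_n(0,0)=\overline{G_n}$. If we compute $v[I]$ by integrating $v'$ along three sides of the reflection of $Q_I$ and use \eqref{eq:bloch}, we find
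\begin{equation}\label{eq:boxes}
\Bigl|v'(\bar z)-\frac{v[I]}{|I|}\Bigr|\le C\Bigl(1+\log\frac{|I|}{y}\Bigr),\qquad z\in Q_I .
\end{equation}

\subsection{Passing to the disk}
Let $\omega(z)=e^{2\pi iz}$. The pullback $\mu=(\hat\mu\circ\omega)\,\overline{\omega'}/\omega'$ is a bijection between the coefficients $|\hat\mu|\le\chi_\DD$ and the $1$-periodic elements of $\M$.

\begin{lemma}\label{lem:disk}
If $\mu\in\M$ is $1$-periodic, then
\[
\sigma^2(\mathcal S\hat\mu)=\limsup_{n\to\infty}\frac{\E|G_n|^2}{n\log2}.
\]
\end{lemma}

\begin{proof}
Let $H$ be the Cauchy transform of $\hat\mu$, so that $\bar\partial H=\hat\mu$ and $\partial H=\mathcal S\hat\mu$. It is bounded and has modulus of continuity $\OO(r\log\frac1r)$. Hence $u=(H\circ\omega-H(0))/\omega'$ is $1$-periodic, is $\OO(1+|y|)$, and satisfies $\bar\partial u=\mu$. The entire function $v-u$ has subquadratic growth and takes the same value at $0$ and $1$, so it is constant. In the lower half-plane, this gives
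\[
v'=(\mathcal S\hat\mu)\circ\omega-\frac{H\circ\omega-H(0)}{\omega}=(\mathcal S\hat\mu)\circ\omega+\OO(1).
\]
By \eqref{eq:boxes}, $\mathcal S\hat\mu(Re^{2\pi ix})=G_n(x)+\OO(1)$ when $2^{-n-1}<\frac{1}{2\pi}\log R\le2^{-n}$. The lemma follows.
\end{proof}

\subsection{Local variance}
Define the bounded function
\[
\var(\mu)=4\int_Wy\,|v_\mu''(\bar z)|^2\,dm(z).
\]
By scaling, $|I|\var(\mu_I)=4\int_{W_I}y\,|v_\mu''(\bar z)|^2\,dm$. Ivrii \cite{Ivr2} compared such integrals with the variance of the martingale. We need an exact form of this comparison.

\begin{lemma}\label{lem:green}
For $|\alpha|=1$, there is a bounded function $U$ on $\M$ such that
$2(\re\alpha g)^2=\var+\,U-\PP U$.
\end{lemma}

\begin{proof}
The function $h(z)=\re\alpha v'(\bar z)$ is harmonic in $\HH$, and $|\nabla h|=|v''(\bar z)|$. Put $h_I=\re\alpha v[I]/|I|$, and consider the flux
\[
\Phi_I(\psi)=\int_{\partial Q_I\cap\HH}(\psi\,\partial_ny-y\,\partial_n\psi)\,|dz|,
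\]
where $\partial_n$ is the outward normal derivative. Clearly $\Phi_I(1)=|I|$. Green's formula on $I\times(\varepsilon,|I|)$ gives
\[
\Phi_I(h)=\lim_{\varepsilon\to0}\int_I(h-y\,\partial_yh)(x+i\varepsilon)\,dx=|I|\,h_I .
\]
Indeed, the first term integrates to an increment of $\re\alpha v$, and the second is bounded by $\varepsilon$ times an increment of $v'$, which is $\OO(\varepsilon\log\frac1\varepsilon)$. It follows that
\[
\Phi_I(h^2)=|I|\,h_I^2+\Phi_I\bigl((h-h_I)^2\bigr)=|I|\bigl(h_I^2+U_0(\mu_I)\bigr),
\]
where $U_0(\mu)=\Phi_{[0,1]}(h^2)$. The function $U_0$ is bounded, by \eqref{eq:bloch} and \eqref{eq:boxes}. For $I=[0,1]$, Green's formula on $W$ gives
\[
\Phi_{I_+}(h^2)+\Phi_{I_-}(h^2)-\Phi_I(h^2)=\int_Wy\,\Delta(h^2)\,dm=\tfrac12\var(\mu).
\]
Since $h_I=0$ and $h_{I_\pm}=\pm\re\alpha g(\mu)$, we may take $U=2U_0$.
\end{proof}

From now on, we write
\[
a(\mu)=2\im g(\mu),\qquad\lambda=\Sigma^2\log2 .
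\]
Orthogonality of martingale differences and Lemma \ref{lem:green} with $\alpha=1$ and $\alpha=-i$ show that, uniformly in $\mu$ and $n$,
\begin{equation}\label{eq:three}
\E|G_n|^2=\E\sum_{j<n}\var(\mu_j)+\OO(1)=\E\sum_{j<n}\tfrac12a(\mu_j)^2+\OO(1).
\end{equation}

\section{Fractal approximation}\label{sec:fractal}

Let $\mathcal T$ be a finite partition of $[0,1]$ into at least two dyadic intervals. Let $T(x)$ be the generation of the member of $\mathcal T$ containing $x$, and put
\[
\Omega=Q\setminus\bigcup_{J\in\mathcal T}Q_J .
\]
The images of $\Omega$ under all finite compositions of the maps $A_J$, $J\in\mathcal T$, tile $Q$. Given $\mu\in\M$, we copy $\mu|_\Omega$ onto each tile by the corresponding similarity, extend the result $1$-periodically, and set it to zero for $y>1$. We call the resulting coefficient $\tilde\mu$ the \emph{periodisation} of $\mu$. If $J$ is the image of $[0,1]$ under one of these compositions, then $\tilde\mu_J=\mu$ on $\Omega$. For constant $T$, this is the half-plane version of the construction in \cite[Section 6]{AIPP}.

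\subsection{Curves of large dimension}
We say that a probability distribution $p$ on the intervals of generation $n$ in $[0,1]$ is \emph{balanced} if $p(I_\pm)\le\frac34p(I)$ for all $I$ of generation less than $n$.

\begin{proposition}\label{prop:dimension}
For each $\rho<1$, there is a constant $C_\rho$ with the following property. Let $\mu\in\M$, $|s|,|t|\le\rho$ and $0<\delta\le3$. Suppose that for some $n\ge 1$ and some balanced $p$,
\begin{equation}\label{eq:free}
\mathcal E:=\sum_{|I|=2^{-n}}p(I)\log\frac{|f^\mu_{s,t}[I]|^\delta}{p(I)}\ \ge\ C_\rho .
\end{equation}
Then $\Hdim f^{\tilde\mu}_{s,t}([0,1])\ge\delta$ for some $\tilde\mu\in\M$. If $(s,t)=(k,-k)$ with $0<k\le\rho$, it is enough that $\mathcal E\ge C_\rho k^2$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Periodise $\mu$ with $T\equiv n$, so that $\Omega=[0,1]\times(2^{-n},1]$. Let $\mathcal D$ consist of the intervals in $[0,1]$ whose generation is divisible by $n$. Fix $J\in\mathcal D$ and put $\nu=\tilde\mu_J$. For $j<n$, the coefficients $\mu_j$ and $\nu_j$ agree on
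\[
\{|z|<R_j,\ y>2^{j-n}\},\qquad R_j=2^j\dist(I_j,\{0,1\}).
\]
If $R_j<2^{\lfloor j/2\rfloor}$, then $I_j$ lies in the first or the last interval of generation $\lceil j/2\rceil$. This event has $p$-probability at most $2(3/4)^{j/2}$. Otherwise, $\mu_j$ and $\nu_j$ agree outside a set of spherical area $\OO(2^{-j}+2^{j-n})$. By Lemma \ref{lem:local} and \eqref{eq:cocycle}, replacing $\mu$ with $\nu$ while keeping $p$ changes $\mathcal E$ by at most
\[
C\sum_{j<n}\Bigl((3/4)^{j/2}+(2^{-j}+2^{j-n})^c\Bigr)\le C_\rho ,
\]
with an additional factor $k^2$ when $(s,t)=(k,-k)$. Under our hypothesis, Jensen's inequality now gives $\sum_I|f^\nu_{s,t}[I]|^\delta\ge1$. In terms of $f=f^{\tilde\mu}_{s,t}$, this says that
\begin{equation}\label{eq:moran}
\sum_{I\subset J,\ |I|=2^{-n}|J|}|f[I]|^\delta\ \ge\ |f[J]|^\delta,\qquad J\in\mathcal D .
\end{equation}

\emph{Step 2.} Distribute a unit mass on $[0,1]$ by dividing the mass of each $J\in\mathcal D$ in proportion to the terms of \eqref{eq:moran}. By induction, each $I\in\mathcal D$ receives at most $|f[I]|^\delta$. Given a disk of small radius $r$, consider those maximal $I\in\mathcal D$ with $|f[I]|\le r$ whose images meet the disk. They satisfy $|f[I]|\asymp r$, with constants depending on $n$ and $\rho$. The sets $f(W_I)$ have disjoint interiors, have area $\asymp r^2$, and lie within distance $\OO(r)$ of the disk, so their number is bounded. Thus the image measure of the disk is $\OO(r^\delta)$, and the mass distribution principle completes the proof.
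\end{proof}

\subsection{A Bellman function}
The next result is needed only for Theorem \ref{thm:fourth}. It says that the bound $\sigma^2\le\Sigma^2$ holds at every single step of the martingale, up to a bounded coboundary.

\begin{proposition}\label{prop:bellman}
There is a bounded function $V$ on $\M$ for which
\begin{equation}\label{eq:defect}
d:=\lambda+V-\PP V-\tfrac12a^2\ \ge\ 0 .
\end{equation}
Furthermore, $\inf_{\mu\in\M}\E\sum_{j<n}d(\mu_j)=0$ for every $n\ge1$.
\end{proposition}

\begin{proof}
\emph{Step 1.} For a partition $\mathcal T$ as above, put
\[
\mathcal A(\mu)=\E\sum_{j<T}\var(\mu_j)=4\int_\Omega y\,|v_\mu''(\bar z)|^2\,dm(z).
\]
We claim that if $\nu=\mu$ on $\Omega$, then $|\mathcal A(\nu)-\mathcal A(\mu)|\le C_0$, where $C_0$ is an absolute constant. Set
\[
K_I=\int_{Q_I}\int_{\HH\setminus Q_I}\frac{dm(\zeta)\,dm(z)}{|\zeta-\bar z|^3}.
\]
The inner integral is at most $C/(y+\dist(x,\partial I))$, so $K_I\le C|I|$. The kernel is symmetric in $z$ and $\zeta$, and $\HH\setminus\Omega$ is the union of $\HH\setminus Q$ and the boxes $Q_J$. Hence \eqref{eq:bloch} gives
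\[
|\mathcal A(\nu)-\mathcal A(\mu)|\le C\int_\Omega\int_{\HH\setminus\Omega}\frac{dm(\zeta)\,dm(z)}{|\zeta-\bar z|^3}
\le C\Bigl(K_{[0,1]}+\sum_{J\in\mathcal T}K_J\Bigr)\le C_0 .
\]

\emph{Step 2.} Let $T_N$ be the generation function of the partition obtained by iterating $\mathcal T$ a total of $N$ times. Applying Step 1 to each tile, we see that the periodisation satisfies
\[
\E\sum_{j<T_N}\var(\tilde\mu_j)\ge N\bigl(\mathcal A(\mu)-C_0\bigr).
\]
As $T_N$ is a sum of $N$ independent copies of $T$, we have $\E|T_N-N\,\E T|=\OO(\sqrt N)$. We may therefore replace $T_N$ by $n=\lfloor N\,\E T\rfloor$ at a cost of $\OO(\sqrt N)$. By \eqref{eq:three} and Lemma \ref{lem:disk}, the resulting expectation is at most $(\lambda+o(1))\,n$. Dividing by $N$ and letting $N\to\infty$, we obtain
\[
\E\sum_{j<T}\bigl(\var(\mu_j)-\lambda\bigr)\le C_0 .
\]

\emph{Step 3.} Let $V_0(\mu)$ be the supremum of the left hand side over all finite partitions, including the trivial one with $T\equiv0$. Then $0\le V_0\le C_0$. Since the two halves of $[0,1]$ can be partitioned independently, $V_0\ge\var-\lambda+\PP V_0$. Lemma \ref{lem:green} gives $\frac12a^2=\var+\,U-\PP U$, so \eqref{eq:defect} holds with $V=V_0+U$.

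Finally, \eqref{eq:three} and \eqref{eq:defect} give $\E|G_N|^2=\lambda N-\E\sum_{j<N}d(\mu_j)+\OO(1)$. Suppose that $\E\sum_{j<n}d(\mu_j)\ge c>0$ for all $\mu$. Then $\E|G_N|^2\le(\lambda-c/n)N+\OO(1)$ for all $\mu$, which contradicts Lemma \ref{lem:disk} and the definition of $\Sigma^2$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{The Lyapunov exponent}
Fix a $1$-periodic $\mu\in\M$, and write $\sigma^2=\sigma^2(\mathcal S\hat\mu)$. It suffices to prove Theorems \ref{thm:main} and \ref{thm:beta} with $\sigma^2$ in place of $\Sigma^2$. The functions
\[
\Lambda_n(s,t)=1-\frac{\E L_n(s,t)}{n\log2}
\]
are holomorphic and locally uniformly bounded on $\DD^2$, and
\begin{equation}\label{eq:lyapunov}
\E\log|f_{s,t}[I_n]|=-n\log2\cdot\re\Lambda_n(s,t).
\end{equation}
Applying $\partial_s\partial_t$ to \eqref{eq:meanone} at the origin gives
\[
\partial_s\partial_t\Lambda_n(0,0)=\frac{\E|G_n|^2}{n\log2}.
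\]
By Lemma \ref{lem:disk}, a subsequence of $\Lambda_n$ converges to a function $\Lambda$ with $\partial_s\partial_t\Lambda(0,0)=\sigma^2$. Averaging over rotations retains only the monomials $s^jt^j$, so
\[
\frac1{2\pi}\int_0^{2\pi}\Lambda(e^{i\phi}s,e^{-i\phi}t)\,d\phi=X(st),\qquad X(\zeta)=1+\sigma^2\zeta+X_2\zeta^2+\dots,
\]
where $X$ is holomorphic in $\DD$.

\begin{lemma}\label{lem:X}
If $\eta$ satisfies \eqref{eq:strip}, then $\re X(\eta^2)\ge1/D(k)$. Moreover, $|X_2|\le1$, and for $0<x<1$,
\begin{equation}\label{eq:herglotz}
\re X(x)\le\frac1{1-x},\qquad \re X(-x)\le\frac{1-\sigma^2x}{1-x^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $(s,t)=(e^{i\phi}\eta,e^{-i\phi}\eta)$ and $D(k)<\delta\le3$. By Lemma \ref{lem:strip}, the conclusion of Proposition \ref{prop:dimension} is false, so \eqref{eq:free} fails for the uniform distribution. By \eqref{eq:lyapunov}, this means that
\[
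n\log2\cdot\bigl(1-\delta\re\Lambda_n(s,t)\bigr)<C_\rho\qquad\text{for all }n.
\]
Hence $\re\Lambda(s,t)\ge1/\delta$. Letting $\delta\to D(k)$ and averaging over $\phi$ proves the first claim.

Since $D(k)\le2$ for all $k$, we have $\re X\ge1/2$ throughout $\DD$. By Herglotz's theorem, there is a probability measure $\nu$ on the circle such that
\[
X(\zeta)=\int\frac{d\nu(\phi)}{1-e^{i\phi}\zeta},\qquad\text{and so}\qquad \int\cos\phi\,d\nu=\sigma^2 .
\]
This gives $|X_2|\le1$ and the first inequality in \eqref{eq:herglotz}. The second follows by integrating
\[
\frac{1-x\cos\phi}{1-x^2}-\re\frac1{1+xe^{i\phi}}=\frac{2x^2\sin^2\phi}{(1-x^2)\,|1+xe^{i\phi}|^2}\ \ge\ 0 .\qedhere
\]
\end{proof}

The representation $\sigma^2=\int\cos\phi\,d\nu$ also recovers the upper bound in \eqref{eq:aipp}.

\subsection{Dimension of quasicircles}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Taking $\eta=ik$ in Lemma \ref{lem:X} gives
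\[
\frac1{D(k)}\le\re X(-k^2)\le\frac{1-\sigma^2k^2}{1-k^4},
\]
which proves \eqref{eq:main1}.

For \eqref{eq:main2}, we use the whole region \eqref{eq:strip}. For $u\in\DD$, write $\sqrt\gamma\,\artanh u=p+iq$ and put $\eta(u)=\tanh(p+iq)$. Then $|q|<\arctan k$. With $r=\tanh p$, we have $(\eta-r)/(1-r\eta)=i\tan q$, so $\eta(u)$ satisfies \eqref{eq:strip}. Thus
\[
Y(u)=X(\eta(u)^2)-1/D(k)=Y_0+Y_2u^2+Y_4u^4+\dots
\]
has non-negative real part in $\DD$. From $\eta(u)^2=\gamma u^2+\frac23\gamma(1-\gamma)u^4+\dots$, we read off
\[
Y_0=1-1/D(k),\qquad Y_2=\sigma^2\gamma,\qquad Y_4=\tfrac23\sigma^2\gamma(1-\gamma)+X_2\gamma^2 .
\]
Integrate $\re Y(\rho e^{i\phi})$ against
\[
\tfrac23(1-\cos2\phi)^2=1-\tfrac43\cos2\phi+\tfrac13\cos4\phi
\]
and let $\rho\to1$. As $|X_2|\le1$, the result is
\[
Y_0\ \ge\ \tfrac23Y_2-\tfrac16\re Y_4\ \ge\ \sigma^2\,\frac{\gamma(5+\gamma)}9-\frac{\gamma^2}6 .\qedhere
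\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:numbers}]
The quotient $(\Sigma^2-k^2)/(1-\Sigma^2k^2)$ increases with $\Sigma^2$ and decreases with $k$. For $\Sigma^2=0.9476$ and $k=0.64$, it equals $0.8792\ldots$, which proves the second assertion.

The inequality $D(k)>1+0.85\,k^2$ is equivalent to
\begin{equation}\label{eq:product}
\Bigl(1-\frac1{D(k)}\Bigr)\Bigl(1+\frac1{0.85\,k^2}\Bigr)>1 .
\end{equation}
By \eqref{eq:main2} and \eqref{eq:lattice}, the first factor is at least $\gamma(0.5264-0.0614\,\gamma)$. Put $u=\arctan k$, so that $u^2=\pi^2\gamma/16$. We have $k^{-2}=\cot^2u\ge u^{-2}-\frac23+\frac1{15}u^2$, because the remaining Laurent coefficients are positive. The second factor is therefore at least $\gamma^{-1}(1.907+0.215\,\gamma+0.048\,\gamma^2)$. For $0<\gamma<1$, the product of these two bounds is at least $1.0038-0.004\,\gamma+0.009\,\gamma^2>1$, which proves \eqref{eq:product}.
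\end{proof}

\subsection{Integral means}

\begin{proof}[Proof of Theorem \ref{thm:beta}]
Let $0<u,\rho<1$, and put $s=ue^{i\phi}$ and $t=-\rho e^{-i\phi}$. The maps $f=f_{s,t}$ and $\psi=f_{s,\bar s}$ have the same Beltrami coefficient in $\HH$, and $\psi(\HH)=\HH$. Hence $\varphi=f\circ\psi^{-1}$ is conformal in $\HH$.

Let $\beta>B(\tau)$. The restriction of $\varphi$ to a large half-disk is bounded, and the Riemann map of the half-disk extends conformally across the interior of its diameter. It follows that
\[
\int_{\psi(Q)}|\varphi'|^\tau\,y^{\beta-1}\,dm<\infty .
\]
The set $\psi(W_I)$ has area $\asymp|\psi[I]|^2$. On this set $y\asymp|\psi[I]|$, and Koebe's theorem gives $|\varphi'|\asymp|f[I]|/|\psi[I]|$. Summing over all dyadic $I\subset[0,1]$, we get
\[
\sum_I|\psi[I]|^{1+\beta-\tau}\,|f[I]|^\tau<\infty .
\]
By Jensen's inequality and \eqref{eq:lyapunov}, the logarithm of the contribution of generation $n$ is at least
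\[
n\log2\cdot\bigl(1-(1+\beta-\tau)\re\Lambda_n(s,\bar s)-\tau\re\Lambda_n(s,t)\bigr).
\]
Therefore $(1+\beta-\tau)\re\Lambda(s,\bar s)+\tau\re\Lambda(s,t)\ge1$. We average over $\phi$, and let $\rho\to1$ and $\beta\to B(\tau)$, to obtain
\[
(1+B(\tau)-\tau)\re X(u^2)+\tau\re X(-u)\ge1 .
\]
The maps $(1-z)^\varepsilon$ show that $1+B(\tau)-\tau\ge0$, so we may insert both bounds from \eqref{eq:herglotz}. After multiplying by $1-u^2$, we are left with
\[
B(\tau)\ge\tau\sigma^2u-u^2 .
\]
By continuity, this holds for $0\le u\le1$. Now take $u=\tau\sigma^2/2$.
\end{proof}

\section{The term of order four}\label{sec:fourth}

\subsection{Definition of the coefficient}
In this section, $f=f^\mu_{k,-k}$ and $\theta=k^2$. By \eqref{eq:symmetry}, $w(\mu;k,-k)=iak+bk^2+\dots$, where $a=a(\mu)$ is as before and $b=b(\mu)$ is real. In view of \eqref{eq:even},
\begin{equation}\label{eq:taylor}
\re\ell_\pm(\mu;k,-k)=\theta\bigl(\tfrac12a^2\pm b\bigr)+\theta^2c_\pm+\OO(\theta^3).
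\end{equation}
By the Cauchy estimates, the functions $a,b,c_\pm$ are bounded on $\M$ and the error term is uniform. With $V$ and $d$ from Proposition \ref{prop:bellman}, define the bounded functions
\[
q=b+\tfrac12\bigl(V(\mu_+)-V(\mu_-)\bigr),\qquad F=\tfrac12\bigl(q^2+c_++c_-+\Sigma^2a^2\bigr),
\]
and set
\begin{equation}\label{eq:Xi}
\Xi=\inf_{n,N\ge1}\ \sup_{\mu\in\M}\ \frac1{n\log2}\,\E\sum_{j<n}\bigl(F(\mu_j)-N\,d(\mu_j)\bigr).
\end{equation}
Roughly speaking, we maximise the mean of $F$ among the coefficients that are extremal for $\Sigma^2$. By the two assertions of Proposition \ref{prop:bellman}, $\inf F\le\Xi\log2\le\sup F$, so $\Xi$ is finite.

\subsection{A change of measure}
Fix $\xi\in\R$, and let $\delta=1+\Sigma^2\theta+\xi\theta^2$ with $\theta$ small. Constants may depend on $\xi$ but not on $\mu$. Put
\[
\Delta_\pm(\mu)=(1-\delta)\log2+\delta\re\ell_\pm(\mu;k,-k)+\theta\bigl(V(\mu_\pm)-V(\mu)\bigr).
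\]
From \eqref{eq:taylor} and \eqref{eq:defect},
\[
\Delta_\pm=\theta(-d\pm q)+\theta^2\bigl(c_\pm+\Sigma^2(\tfrac12a^2\pm b)-\xi\log2\bigr)+\OO(\theta^3).
\]
Consequently,
\begin{equation}\label{eq:Psi}
\Psi:=\log\frac{e^{\Delta_+}+e^{\Delta_-}}2=-\theta d+\theta^2(F-\xi\log2)+\OO(\theta^3).
\end{equation}
The numbers $p_\pm=\frac12e^{\Delta_\pm-\Psi}$ add up to $1$ and equal $\frac12+\OO(\theta)$. For small $\theta$, the formula $p(I_n)=\prod_{j<n}p_{\epsilon_j}(\mu_j)$ thus defines a balanced distribution. By \eqref{eq:cocycle},
\begin{equation}\label{eq:tilt}
|f[I_n]|^\delta\,e^{\theta(V(\mu_n)-V(\mu))}=p(I_n)\exp\sum_{j<n}\Psi(\mu_j).
\end{equation}
Since $2(p_+^2+p_-^2)=1+\OO(\theta^2)$, the density $2^np(I_n)$ has second moment at most $(1+C\theta^2)^n$. Its mean is $1$. Writing $\E_p$ for the expectation under $p$, we deduce from the Cauchy--Schwarz inequality that any function $Z$ of $I_n$ satisfies
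\begin{equation}\label{eq:close}
|\E_pZ-\E Z|\le C\theta\sqrt n\,\|Z\|_\infty,\qquad n\theta^2\le1 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:fourth}}
We show that for all sufficiently small $k$, one has $D(k)\le\delta$ if $\xi>\Xi$, and $D(k)\ge\delta$ if $\xi<\Xi$.

\medskip
\noindent\emph{Step 1.} Let $\xi>\Xi$. By \eqref{eq:Xi}, there are $n,N$ and $\varepsilon>0$ for which
\[
Z=\sum_{j<n}\bigl(F(\mu_j)-N\,d(\mu_j)-\xi\log2\bigr)
\]
satisfies $\E Z\le-\varepsilon$ for every $\mu\in\M$. We keep $n$ and $N$ fixed. When $\theta\le1/N$, the inequality $d\ge0$ and \eqref{eq:Psi} give $\sum_{j<n}\Psi(\mu_j)\le\theta^2Z+\OO(\theta^3)$. By \eqref{eq:close},
\[
\E_p\exp\sum_{j<n}\Psi(\mu_j)\le1-\varepsilon\theta^2+\OO(\theta^3)\le1
\]
for small $\theta$, uniformly in $\mu$. According to \eqref{eq:tilt}, this means that
\[
\sum_{|I|=2^{-n}}|f[I]|^\delta\,e^{\theta V(\mu_I)}\le e^{\theta V(\mu)},\qquad\mu\in\M .
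\]
Applying this inequality to each $\mu_I$ and iterating, we obtain it with any multiple of $n$ in place of $n$. Since $V$ is bounded and the diameter of $f(I)$ is comparable to $|f[I]|$, the set $f([0,1])$ has finite $\delta$-dimensional Hausdorff measure. By \eqref{eq:antisym}, $D(k)\le\delta$.

\medskip
\noindent\emph{Step 2.} Let $\xi<\Xi$. We need blocks long enough to absorb the cost of periodisation, but short enough for $p$ to remain close to Lebesgue measure. Take $n=\lceil\theta^{-3/2}\rceil$ and $N=n2^n$. By \eqref{eq:Xi}, some $\mu\in\M$ satisfies
\[
\E\sum_{j<n}\bigl(F(\mu_j)-N\,d(\mu_j)\bigr)\ge n\,\Xi\log2-1 .
\]
As $d\ge0$ and $F$ is bounded, it follows that
\[
\E\sum_{j<n}F(\mu_j)\ge n\,\Xi\log2-1,\qquad \E\sum_{j<n}d(\mu_j)\le C\,2^{-n}.
\]
The sum $\sum_{j<n}d(\mu_j)$ is non-negative and constant on intervals of length $2^{-n}$, so it is at most $C$ everywhere. Using \eqref{eq:tilt}, \eqref{eq:Psi} and \eqref{eq:close}, we can now estimate the quantity in \eqref{eq:free}:
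\begin{align*}
\mathcal E=\E_p\sum_{j<n}\Psi(\mu_j)+\OO(\theta)
&\ge n\theta^2(\Xi-\xi)\log2-C\bigl(\theta+n^{3/2}\theta^3\bigr)\\
&\ge\theta^{1/2}(\Xi-\xi)\log2-C\theta^{3/4}.
\end{align*}
For small $\theta$, this exceeds $C_{1/2}\,\theta$, and Proposition \ref{prop:dimension} gives $D(k)\ge\delta$.

\medskip
The two steps prove the expansion. The right hand side of \eqref{eq:main1} equals $1+\Sigma^2k^2+(\Sigma^4-1)k^4+\OO(k^6)$, so $\Xi\ge\Sigma^4-1$. \qed

\end{document}
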